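\documentclass{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\x}{\mathbf{x}}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Rank three instanton homology is the tensor square\\ of rank two instanton homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a balanced sutured manifold with vanishing second homology, we prove that $U(3)$ sutured instanton homology is the tensor square of $U(2)$ sutured instanton homology. This determines the rank three framed instanton homology of every rational homology sphere, and the rank three homology of every knot in such a manifold, in terms of rank two. It is a Floer-theoretic form of a prediction of Mari\~no and Moore. The proof gives an exact cube which replaces Floer's triangle in rank three, and a combinatorial formula for both groups on a sutured handlebody.
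\end{abstract}

\section{Introduction}

Floer's instanton homology is built from connections on a rank two bundle over a 3-manifold. Kronheimer and Mrowka \cite{km-knot} extended it to bundles of any rank $N$ whose degree on some surface is prime to $N$. In each rank, the operators acting on these groups are governed by the case of a surface times a circle. For $N=2$ that ring was found by Mu\~noz \cite{munoz}, and its finer structure was studied by Chen and Scaduto \cite{cs}. Its spectrum underlies the sutured instanton homology $SHI^2$ of \cite{km-sutures}. Daemi and Xie \cite{dx} and Daemi, Iida and Scaduto \cite{dis} found enough of the spectrum for $N=3$ to define an invariant $SHI^3$ of balanced sutured manifolds. It includes a framed homology $I^{\#,3}$ of closed 3-manifolds and a knot homology $KHI^3$.

It is shown in \cite{dis} that $SHI^3$ is non-zero for taut sutured manifolds, and that $I^{\#,3}(Y)$ has Euler characteristic $|H_1(Y;\Z)|^2$ when $b_1(Y)=0$. This leaves open what the groups are, and whether they contain more than the rank two groups do. Our first result answers both questions when $H_2=0$. Write $\cS(M)$ for the set of relative spin$^c$ structures of a sutured manifold $M$ modulo torsion. The group $SHI^2(M)$ is graded by $\cS(M)$, and we will see that $SHI^3(M)$ is graded by $\cS(M)\times\cS(M)$. All coefficients are complex.

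\begin{theorem}\label{thm:main}
Let $M$ be a connected balanced sutured manifold with $H_2(M;\Z)=0$. For all $s_1,s_2\in\cS(M)$ there is an isomorphism of vector spaces
\[
SHI^3(M;s_1,s_2)\;\cong\; SHI^2(M;s_1)\otimes SHI^2(M;s_2).
\]
\end{theorem}

\noindent Taking $M$ to be the complement of a ball, or of a knot, gives the following.

\begin{corollary}
If $Y$ is a rational homology sphere and $K\subset Y$ is a knot, then
\[
I^{\#,3}(Y)\cong I^\#(Y)\otimes I^\#(Y),\qquad KHI^3(Y,K)\cong KHI(Y,K)\otimes KHI(Y,K).
\]
The second isomorphism takes the bigrading to the pair of Alexander gradings.
\end{corollary}

\noindent Thus the known computations and detection theorems pass to rank three. For example, by \cite{bs-trefoil}, a knot in $S^3$ has $\dim KHI^3=9$ if and only if it is a trefoil.

Our second result computes both sides of Theorem \ref{thm:main} for handlebodies with arbitrary sutures. The general case is reduced to this one. We write $H^{BM}_*$ for Borel--Moore homology.

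\begin{theorem}\label{thm:model}
Let $M$ be a balanced sutured handlebody. For each $s\in\cS(M)$ there is a finite union $P_s\subset\R^k$ of open cells of the unit cubical grid, cut out by explicit conditions of the forms $p_i=c$ and $c\leqslant\lceil p_i\rceil-\lfloor p_j\rfloor\leqslant c'$, such that
\[
SHI^2(M;s)\cong H^{BM}_*(P_s),\qquad SHI^3(M;s_1,s_2)\cong H_*^{BM}(P_{s_1}\times P_{s_2}).
\]
\end{theorem}

A tensor square cannot satisfy Floer's exact triangle, so the usual means of computing are not available in rank three. We use the following substitute. Drill $N$ parallel arcs with ends on the sutures out of $M$, and let the sutures make one full turn along each tube. For $v\subset\{1,\dots,N\}$ let $M_v$ be the result of drilling only the arcs in $v$.

\begin{theorem}\label{thm:cube}
For $N\in\{2,3\}$ and any balanced sutured manifold $M$, the cube of maps which fill in these tubes is acyclic. In particular there is a spectral sequence
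\[
E^1=\bigoplus_{v\neq\emptyset}SHI^N(M_v)\;\;\Longrightarrow\;\; SHI^N(M).
\]
\end{theorem}

\medskip
\noindent\textbf{Further discussion.} We do not claim that the isomorphism of Theorem \ref{thm:main} is natural, and we do not keep track of mod 2 gradings. Manifolds with $H_2\neq0$, including a surface times a circle, are not covered. Neither are ranks $N\geqslant4$.

A different substitute for the triangle, a surgery tetragon, was found by Culler, Daemi and Xie \cite{cdx}; it is not used here. In rank two, the method of drilling arcs and twisting the sutures many times is due to Li and Ye \cite{ly} and Baldwin, Li and Ye \cite{bly}, and Section \ref{sec:general} proves a rank three version of their stabilization principle. A spectral sequence from knot Floer homology to $KHI$ is the subject of \cite{blsy}, and the preprint \cite{iso} announces an isomorphism between $SHI^2$ and sutured Heegaard Floer homology. We use neither. Wherever that isomorphism holds and $H_2=0$, Theorem \ref{thm:main} identifies $SHI^3$ with the tensor square of Heegaard Floer homology. Our gradings follow Li and Ghosh \cite{li,gl}. Their chain level form is a variant of rank two constructions of Ye and Tang \cite{ye,ty}. Cutting discs into squares is an idea from \cite{zarev,mathews}.

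\medskip
\noindent\textbf{Outline.} Section \ref{sec:analogy} is motivation. Section \ref{sec:structure} lists what we need from gauge theory. In Section \ref{sec:tubes} we study the filling of one tube. Theorems \ref{thm:cube}, \ref{thm:model} and \ref{thm:main} are proved in Sections \ref{sec:cube}, \ref{sec:handlebody} and \ref{sec:general}. An appendix adapts two rank two constructions, gradings and cubes, to our setting.

\section{The analogy with four-manifold invariants}\label{sec:analogy}

The rank two Donaldson series of a 4-manifold of simple type is a Gaussian times a sum of exponentials indexed by basic classes. By the structure theorem of \cite{dis}, the rank three series is a similar sum indexed by \emph{pairs} of classes. Mari\~no and Moore \cite{mm} predicted on physical grounds that the coefficient of a pair is, up to an explicit factor, the product of the two rank two coefficients. Theorem \ref{thm:main} is the same statement one dimension lower, with vector spaces in place of numbers.

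The square appears in our proof as follows. After enough drilling, a handlebody falls into balls glued along discs that meet the sutures four times. Its rank two homology then has a basis resembling the set of perfect matchings of a trivalent graph. Two matchings differ along disjoint cycles, and in rank three each cycle contributes a single dimension. So rank three has a basis of pairs of matchings. What remains is to fill the tubes back in, and to show that the resulting differential is forced.

\section{The structure of the sutured instanton homology}\label{sec:structure}

Throughout, $N\in\{2,3\}$ and $r=N-1$. For an admissible rank $N$ bundle over a closed 3-manifold $Y$, let $I(Y)$ be the generalized eigenspace in instanton homology on which $\mu(\mathrm{pt})=2$ if $N=2$, and $(\mu_2(\mathrm{pt}),\mu_3(\mathrm{pt}))=(3,0)$ if $N=3$. By the symmetry coming from the cyclic grading, it has at most $1/N$ of the total dimension. We use the following published results.

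\begin{itemize}
\item[(G1)] \emph{Eigenvalues} \cite[\S7]{km-sutures}, \cite[\S2]{dis}. The space $I(Y)$ is a sum of generalized eigenspaces indexed by homomorphisms $K_1,\dots,K_r:H_2(Y)\to2\Z$. The eigenvalues are $\mu=K_1$ if $N=2$, and
\[
\mu_2=\tfrac{\sqrt3}{2}(K_1+K_2),\qquad \mu_3=\tfrac{\sqrt{-3}}{2}(K_1-K_2)
\]
if $N=3$. On a non-zero summand $|K_j(S)|\leqslant-\chi(S)$ for each surface $S$ without sphere components. As in \cite[\S7]{km-sutures}, the statement for general $Y$ follows from that for a surface times a circle.

\item[(G2)] \emph{Excision} \cite[\S7]{km-sutures}, \cite[\S5]{dx}, \cite[\S\S2, 5]{dis}. Let $R$ be a connected surface of positive genus on which the degree is prime to $N$. Write $I(Y|R)$ for the part with all $K_j(R)=-\chi(R)$. This is $\C$ if $Y$ fibers with fiber $R$. Excision cobordisms along such surfaces induce isomorphisms on these parts.

\item[(G3)] \emph{Blowing up} \cite{fs}, \cite{culler}, \cite[\S2]{dx}. Suppose the point classes act by the scalars above. Blow up, with exceptional sphere $E$, and insert $\exp(\sum t_k\mu_k(E))$. This multiplies the invariant by $uB$, or by $\pm uB'$ if $E$ is added to the first Chern class. Here $u$ is an invertible power series, $uB=1$ at $t=0$, and
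\[
\begin{array}{lll}
N=2:& B=1+X_1,& B'=1-X_1,\\
N=3:& B=1+2X_1+2X_2+X_1X_2,& B'=1+2\zeta X_1+2\zeta^{-1}X_2+X_1X_2.
\end{array}
\]
We have put $X_1=e^{2t}$ in the first case and $X_{1},X_2=\exp(\sqrt3t_2\pm\sqrt{-3}t_3)$ in the second, and $\zeta$ is a primitive cube root of unity. The formula is local, and we apply it to cobordisms.

\item[(G4)] \emph{The $K3$ surface} has non-zero invariant after projection to the above eigenvalue of the point classes. For $N=3$ this is \cite[Thm.~1]{dx}.
\end{itemize}

A balanced sutured manifold $M=(M,\gamma)$ has closures $(Y,R)$, and $SHI^N(M)=I(Y|R)$. We abbreviate this to $\I(M)$. When we mean rank two specifically we write $V(M)$.

An element $x\in\cS(M)$ is represented by a nowhere zero vector field $\xi$ with the standard behavior on $\partial M$ \cite{juhasz}. The set $\cS(M)$ is a torsor over $H_1(M)/\text{torsion}$. Extend $\xi$ vertically over a closure, and let $e_x$ be minus the Euler class of $\xi^\perp$.

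Let $D$ be a cooriented proper disc whose boundary crosses $\gamma$ in $2n>0$ points. We call it a \emph{product disc} if $n=1$ and a \emph{square} if $n=2$. Project $\xi$ to $D$, and let $d_D(x)$ be minus the total index of those zeros at which $\xi$ points to the negative side. Then $d_D$ is an affine function whose linear part is, up to sign, intersection with $D$, and $d_D+d_{-D}=n-1$. If outward cooriented discs $D_i$ cut out a ball $B$, the Poincar\'e--Hopf theorem gives the \emph{balance formula}
\begin{equation}\label{eq:balance}
\sum_i\big(d_{D_i}-d_{-D_i}\big)=\chi(R_-\cap B)-\chi(R_+\cap B).
\end{equation}
We say that $d_D(x)$ is \emph{in range} if $0\leqslant d_D(x)\leqslant n-1$. The next proposition is proved in the appendix.

\begin{prop}\label{prop:sutured}
There is a decomposition $\I(M)=\bigoplus\I(M;\x)$ over $\x=(x_1,\dots,x_r)\in\cS(M)^r$, such that in any closure $K_j=e_{x_j}$ on $\I(M;\x)$. It has the following properties.
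\begin{itemize}
\item[(a)] A ball with one suture has $\I=\C$, and disjoint unions give tensor products.
\item[(b)] If $\I(M;\x)\neq0$, then every $d_D(x_j)$ is in range.
\item[(c)] Let $M'$ be obtained by decomposing along disjoint cooriented discs $D_i$. Then $\I(M')$ is the part of $\I(M)$ where $d_{D_i}(x_j)=0$ for all $i,j$, compatibly with the map $\cS(M')\to\cS(M)$.
\item[(d)] Suppose this $M'$ has a component which is a ball with several sutures, or a solid torus with meridional sutures. If for \emph{some} $j$ we have $d_{D_i}(x_j)=0$ for all $i$, then $\I(M;\x)=0$.
\end{itemize}
These isomorphisms commute with the maps of 2-handles attached in the interior of $M$, away from the discs.
\end{prop}

We call $x$ a \emph{state} if $V(M;x)\neq0$. Suppose that $M$ is cut into balls by product discs and squares. If $x$ is in range on all of them, we can coorient them so that $d(x)=0$ and then decompose. By the proposition, $x$ is a state exactly when it is in range and each resulting ball has a single suture. Moreover,
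\begin{equation}\label{eq:states}
\dim V(M;x)\leqslant1,\qquad\text{and}\qquad \I(M;\x)=0\ \text{ unless every $x_j$ is a state.}
\end{equation}
In rank three, a square $Q$ is \emph{split} by $\x$ if $d_Q(x_1)\neq d_Q(x_2)$. Part (c) lets us decompose along any square that is not split. In rank two no square is split.

\section{Computing the filling maps}\label{sec:tubes}

Let $T\subset M$ be a proper arc with ends on $\gamma$. Identify a neighborhood with a box $[-1,1]^2\times[0,1]$ in which $T$ is vertical. We arrange that $\gamma$ is the \emph{line} $\{0\}\times[-1,1]$ on the top and on the bottom, with $R_+$ on the same side of both. Drill out $T$, and join the cut ends of the bottom line to those of the top line by two parallel arcs making $n$ full turns. The result is a balanced sutured manifold $M_T$ with a \emph{tube of twisting $n$}. Let $m$ be the meridian of the tube, pushed into the interior and framed by the boundary. We fix the sign of $n$ by requiring that $(-1)$-surgery on $m$ raises $n$ by one. A tube is \emph{standard} if $n=1$. A \emph{row} consists of standard tubes at several points of the line in one box.

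By the description of contact 2-handles in \cite{bs-contact}, $0$-surgery on $m$ gives $M$ with a product 1-handle attached. It therefore turns a closure of $M_T$ into a closure of $M$. The trace of the surgery defines the \emph{filling map} $\I(M_T)\to\I(M)$. It covers the natural map $\cS(M_T)\to\cS(M)$, because surfaces in $M$ can be moved off $T$. That map preserves $d_D$ for discs disjoint from $T$. Filling maps of disjoint tubes commute up to sign.

The sutures of a standard tube cross its left side at a lower point $l^-$ and an upper point $l^+$, and its right side at $r^-$ and $r^+$. Write $b$ and $t$ for the bottom and top lines. With the plane suitably oriented, the arcs on the two halves of the tube are
\begin{equation}\label{eq:arcs}
\text{front:}\quad b\,r^-,\;\; l^-r^+,\;\; l^+t;\qquad\qquad\text{back:}\quad b\,l^-,\;\; r^-l^+,\;\; r^+t.
\end{equation}
For twisting $-1$ the two lists are exchanged. The following facts are read off from (\ref{eq:arcs}).

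\begin{itemize}
\item[(T1)] A vertical disc that joins two standard tubes and misses the lines is a square. One that joins a standard tube to a vertical boundary wall without sutures is a product disc.
\item[(T2)] The left and right squares joining consecutive tubes of a row bound a \emph{lens}, which is a square times an interval. One decomposition along this square joins points of the same name, and merges the tubes into one standard tube. The other gives a tube of twisting $0$. We coorient the square so that the first has $d=0$, and call $d$ the \emph{jump} between the tubes.
\item[(T3)] Between a standard tube and an adjacent tube of twisting $-1$ there is a product disc. Decomposing along it joins points of the same name. So consecutive tubes of twistings $1,-1,1$ merge into one standard tube.
\item[(T4)] Consider a \emph{prism} over a polygon free of lines, with standard tubes at its corners and discs as in (T1) for faces. Its sutures are two horizontal circles interrupted by the faces. After decomposing, each square either lets both circles pass or joins the upper to the lower. A wall with its two product discs counts as one face of the second kind. The decomposed prism is balanced only if exactly one face is of the second kind, and then it has one suture.
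\end{itemize}

\noindent By (T4) and (\ref{eq:balance}), applied to triangles, jumps add along a row.

\begin{lemma}\label{lem:lefschetz}
Let $T$ be pushed in from an arc of $R_+$ or $R_-$. Normalize twisting so that it is $0$ when the disc between the tube and the arc misses the sutures. For twisting $1$ the filling map is an isomorphism.
\end{lemma}

\begin{proof}
The disc is a product disc meeting $m$ once. Twisting $m$ about it gives a curve $c$ that misses the sutures and is non-separating in $R$. The knots $m$ and $c$ are isotopic, and the framing of $m$ is $\pm1$ relative to $R$. The sign is local, so we may find it when $M$ is a ball with one suture. There $c$ is the core of the solid torus $M_T$. Since $(+1)$-surgery on $m$ makes the sutures meridional, it is $0$-surgery on $c$, and the sign is $-1$.

So the filling is a Lefschetz handle. By excision along $R$, its map is an isomorphism times a scalar, namely the map of the same handle on $R\times S^1$. By excision along tori parallel to $c\times S^1$, we may take $R$ to be a torus. An elliptic $K3$ surface, with the bundle given by a section, contains $24$ such handles in sequence. By (G4) the scalar is non-zero.
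\end{proof}

Let $L_n$ be a ball with one suture from which an unknotted tube of twisting $n$ is removed, normalized as in Lemma \ref{lem:lefschetz}. It is a solid torus with two sutures, each winding $|n|$ times.

\begin{lemma}\label{lem:torus}
For $n\geqslant1$, the group $\I(L_n)$ has dimension one in each grading in $\{0,\dots,n-1\}^r$, as measured by a meridian disc, and vanishes in all others. The filling map is non-zero on each of these lines. For $n\leqslant0$ the filling map is zero.
\end{lemma}

\begin{proof}
Let $n\geqslant1$. We first bound the dimension. As in \cite[\S5.3]{dx} we may use the genus one closure $L_n\cup(S^1\times F)$, where $F$ is a punctured torus, $S^1$ is glued to a suture, and $\partial F$ to a longitude. Its flat connections are the conjugacy classes of $J,A,A',C\in SU(N)$ with
\[
[J,A]=e^{2\pi i/N},\qquad [J,A']=1,\qquad [A,A']=C,\qquad C^n=J.
\]
The first equation determines the conjugacy class of $J$, which is regular. It also says that $A$ acts on the maximal torus containing $J$ as a Coxeter element $\tau$. The endomorphism $1-\tau$ of this torus is onto, with kernel of order $N$. So $A$ is unique up to conjugacy, there are $n^r$ choices of $C$, and then $N$ choices of $A'$. Each step is infinitesimally rigid, so these connections are non-degenerate. Hence $\dim\I(L_n)\leqslant n^r$.

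Now take a closure in which the meridian disc extends to a closed class $\bar D$. Pass from $L_1$ to $L_n$ by $n-1$ handles along $(-1)$-framed copies of $m$, apply $\exp(\sum t_k\mu_k(\bar D))$, and fill. The result is a scalar $f(t)$. By handle slides, the cobordism is the filling of $L_1$ blown up $n-1$ times, and each exceptional sphere meets $\bar D$ once. By (G3) and Lemma \ref{lem:lefschetz}, $f=gB^{n-1}$ for a power series $g$ with $g(0)\neq0$. Adding the exceptional spheres to the first Chern class gives $f'=\pm gB'^{\,n-1}$ instead.

By (G1), both $f$ and $f'$ lie in the factorial ring $\C[t][X_j^{\pm1}]$. There $B$ and $B'$ are coprime, so $B^{n-1}$ divides $f$. By Proposition \ref{prop:sutured}(b), the exponents of each $X_j$ in $f$ lie in an interval of length $n-1$. So $f$ is $B^{n-1}$ times a monomial times a non-zero polynomial in $t$. All $n^r$ coefficients of $B^{n-1}$ are positive. Thus filling is non-zero in each of $n^r$ gradings, and the dimension bound finishes the case $n\geqslant 1$.

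For $n\leqslant0$, the same handle slides and (G3) at $t=0$ factor the filling map through $\I(L_0)=0$.
\end{proof}

\begin{lemma}\label{lem:ball}
Let $T$ be unknotted in a ball that is cut out of $M$ by product discs and by squares not split by $\x$. Suppose the filling map to $\I(M;\x)$ is non-zero on some lift of $\x$. Then it is an isomorphism on every non-zero summand of $\I(M_T)$ given by a lift of $\x$.
\end{lemma}

\begin{proof}
Decompose along the faces. The ball has one suture, since $\I(M;\x)\neq0$. The part of $\I(M_T)$ over $\x$ becomes $\I(M;\x)\otimes\I(L_n)$ for some $n$, with filling acting on the second factor. Apply Lemma \ref{lem:torus}.
\end{proof}

A \emph{front} is an arc $a\subset\partial M$ with ends on $\gamma$ that crosses $\gamma$ once. The vertical arc on either half of a standard tube is an example. All fronts have the same neighborhood, so we may speak of a row in front of $a$, and of the jump between $a$ and a tube.

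\begin{lemma}\label{lem:unit}
Let $z$ be a standard tube in front of $a$. Filling is an isomorphism onto $\I(M)$ from the part of $\I(M_z)$ where all $r$ jumps are $0$.
\end{lemma}

\begin{proof}
By (T2) the dimensions agree, so we prove surjectivity. Measure the twisting $\tau$ of a tube parallel to $a$ against the disc between them. That disc meets the sutures $1+2|\tau|$ times. By (T2) and (T3), a standard tube has $\tau=3/2$.

Cut $a$ at its crossing into arcs $a_1\subset R_+$ and $a_2\subset R_-$, and separate the two new ends slightly along $\gamma$. Drill tubes along $a_1$ and $a_2$ as in Lemma \ref{lem:lefschetz}. Filling both is an isomorphism. By a handle slide, we may instead attach the first handle along the band sum of the two meridians, taken along the short piece of $\gamma$. This leaves one tube parallel to $a$, made of the two tubes and a U-turn lying over $\gamma$. Rotating the U-turn into the plane of $a$ puts a quarter turn in each of its legs. So $\tau=1+1\pm\frac12$, and the two signs correspond to the two orders of the new ends along $\gamma$. Choose the order giving $3/2$. We have then factored an isomorphism through the filling of $z$.

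The square between $a$ and $z$ is homologous to the sum of the two product discs. By (\ref{eq:balance}), the image of the first map therefore lies where all $r$ jumps equal one constant, which depends only on the local picture. If $a$ is the front of the tube of $L_1$, then jump $1$ gives $\I(L_0)=0$ by (T2), while $\I(L_1)\neq0$. So the constant is $0$.
\end{proof}

\section{The exact cube}\label{sec:cube}

Let $J$ be a finite set of disjoint tubes in $M$, and let $M_v$ have the tubes in $v\subset J$ drilled. Surgery on meridians turns a closure of $M_J$ into closures $Y_v$ of all the $M_v$. The usual families of metrics make the sum of the Floer complexes of the $Y_v$ into a complex, which we call a \emph{cube}. The following is proved in the appendix.

\begin{prop}\label{prop:cube}
Up to filtered homotopy equivalence, the cube has a $\Z/2$-graded summand
\[
\cC(M,J)=\bigoplus_{v\subset J}\I(M_v),\qquad D=\sum_{v\supsetneq v'}D_{vv'},
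\]
whose edge maps are the filling maps up to sign.
\begin{itemize}
\item[(a)] If the meridians are independent in $H_1(M_J;\Q)$, we can arrange that every $D_{vv'}$ covers the map $\cS(M_v)^r\to\cS(M_{v'})^r$.
\item[(b)] A cobordism that is a product near the meridians induces a map of cubes, compatible with faces. The cube of a disjoint union is the tensor product of the cubes.
\item[(c)] A curve $c$ disjoint from the meridians gives odd chain maps $\psi_k$ of the cube inducing $\mu_k(c)$, for $2\leqslant k\leqslant N$. Suppose $c$ bounds a surface $S$ that meets only the meridian of $z$. Then $S$ gives a null-homotopy of $\psi_k$ on the face $\{v\ni z\}$. At a vertex, the difference of two such null-homotopies induces $\mu_k(S-S')$.
\end{itemize}
\end{prop}

The cobordisms we use preserve the summands $\I$ on the homology of each vertex. Composing with inclusion and projection, we obtain maps of the complexes $\cC$. In particular, by excision, the homology of $\cC$ and of its faces does not depend on the closure.

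We first treat one example. Let $U=S^2\times[0,1]$, with the equator as suture at each end. Let $J=\{1,\dots,N\}$ be a row of vertical tubes along the equator.

\begin{lemma}\label{lem:sphere}
The inclusion $\I(U)\to\cC(U,J)$ is zero on homology.
\end{lemma}

\begin{proof}
The genus one closure of $U$ is $(S^1\times S^2)\#T^3$. Its critical set is $N$ Morse--Bott copies of $SU(N)$, so $\dim\I(U)\leqslant2^r$. We show that the connecting map $\partial$ from the homology of $\cC/\I(U)$ to $\I(U)$ has rank at least $2^r$.

If $|v|=1$ then $U_v$ is a ball with one suture. Its filling map is non-zero, because the meridian is a $0$-framed unknot, whose handle is cancelled by a 3-handle. If $|v|\geqslant2$, the tubes cut the equator into $|v|$ gaps, and by (T4) the jumps across the gaps sum to $1$. So a grading in range is an $r$-tuple of gaps. If $|v|=2$ then $U_v=L_2$, by Lemmas \ref{lem:torus} and \ref{lem:unit}. If $|v|=3$, some gap has both jumps $0$, and Lemma \ref{lem:unit} reduces us to $|v|=2$. Thus each $r$-tuple of gaps contributes one line, and all these lines map isomorphically to one line $\C e\subset\I(U)$. We choose generators mapping to $e$. The edge maps then simply merge gaps, with the simplicial signs.

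At the vertex $J$ define $\sigma=[g]-[g']$ if $N=2$, where $g,g'$ are the two gaps. If $N=3$, with gaps $g_i$ in cyclic order, define
\[
\sigma=\sum_{i\in\Z/3}\big([g_i,g_{i+1}]-[g_{i+1},g_i]\big).
\]
Merging any two gaps kills $\sigma$. For $N=3$, the component of $D\sigma$ with $|v|=1$ vanishes by parity. So $\sigma$ is a cycle in $\cC/\I(U)$.

Choose a closure in which the squares between tubes extend to closed classes. Let $S_1$ be a small disc transverse to the first meridian, and $c=\partial S_1$. Adding these closed classes, we obtain surfaces $S_z$ with boundary $c$ that meet only the meridian of $z$. Let $H_z$ be the resulting null-homotopy of $\psi_k$. On the vertices $v\neq\emptyset$ put $H_{vv'}=(H_{\min v'})_{vv'}$ and $\psi_k'=\psi_k-[D,H]$. Up to signs,
\[
(\psi'_k)_{vv'}=\sum_{v\supset u\supset v'}D_{uv'}\,(H_{\min v'}-H_{\min u})_{vu}.
\]
So $\psi_k'$ lowers $|v|$. Its leading term on a generator with first two tubes $z<z'$ fills $z$, and multiplies by the eigenvalue of $\mu_k(S_{z'}-S_z)$. By (G1) this eigenvalue is an affine function of the jumps $j_1,\dots,j_r$ from $z$ to $z'$. Up to sign its linear part is $2j_1$ if $N=2$. If $N=3$ it is $\sqrt3(j_1+j_2)$ for $k=2$ and $\sqrt{-3}(j_1-j_2)$ for $k=3$.

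The constant terms contribute nothing on $\sigma$, since its coefficients sum to zero in each slot. For $N=3$ only the two generators built from the gaps $12$ and $23$ remain, and they contribute equally. With $\theta=\partial\sigma$ we find
\[
\psi_2\theta=\pm2e\quad(N=2),\qquad\qquad\psi_2\psi_3\theta=\pm6\sqrt{-1}\,e\quad(N=3).
\]
The $\psi_k$ anticommute, square to zero, and preserve the image of $\partial$. So that image contains a free module over an exterior algebra on $r$ generators.
\end{proof}

\begin{lemma}\label{lem:front}
If $J$ is a row of $N$ tubes in front of a front $a$, then $\cC(M,J)$ is acyclic.
\end{lemma}

\begin{proof}
We show that the complex of edge maps is acyclic. On a non-zero summand of $\I(M_v)$, the $j$th jump from $a$ to $z\in v$ is non-decreasing in $z$, with values in $\{0,1\}$. Let $i_j\in v\cup\{\infty\}$ be the first tube at which it is $1$. Filling does not decrease any $i_j$, so these indices filter the complex. For fixed $i_1,\dots,i_r$ there is a tube $z\in J$ not among them, since $N>r$. Whenever $z$ is present, all its jumps from its predecessor vanish. By Lemma \ref{lem:unit}, filling $z$ cancels this graded piece.
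\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Let $J'$ be the given row, and extend it backwards by a row $J$ of $N$ more tubes. Consider the inclusion
\[
\iota:\cC(M,J')\longrightarrow\cC(M,J\cup J').
\]
Its cokernel is filtered by the complexes $\cC(M_v,J')$ with $\emptyset\neq v\subset J$. These are acyclic by Lemma \ref{lem:front}, so $\iota$ is a quasi-isomorphism. We show that it is also zero on homology.

Let $o$ be a horizontal circle near the top of the box that encloses exactly the tubes of $J$. Up to a product handle, $0$-surgery on $o$ attaches a 2-handle to $\partial M$ along the parallel circle. This creates a spherical cavity on which the tubes of $J$ end. Push the cavity down to the bottom of the box. A product disc then separates a copy of $U$, containing the row $J$, from a copy of $M$ containing $J'$. Excision, followed by the handle that undoes the surgery on $o$, gives a map of cubes
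\[
p:\cC(M,J')\otimes\cC(U,J)\longrightarrow\cC(M,J\cup J').
\]
On the face where $J$ is filled, $o$ is a $0$-framed unknot, and a 1-handle followed by this 2-handle is a product cobordism. So $p$ restricts to a map $\cC(M,J')\otimes\I(U)\to\cC(M,J')$ that is onto in homology. By Lemma \ref{lem:sphere}, $\iota$ is zero on homology.
\end{proof}

\section{The instanton homology of a handlebody}\label{sec:handlebody}

Here we prove Theorem \ref{thm:model}. We put the handlebody in a normal form, drill rows of tubes, and find in turn the generators, the edge maps and the full differential of the resulting cube.

\subsection{A normal form}

Let $\Sigma$ be a compact oriented surface with boundary, divided into positive and negative parts by a proper 1-manifold $\Gamma$. Give $\Sigma\times[0,1]$ the sutures $\partial(\Gamma\times[0,1])$. Let $\alpha\subset\Sigma$ be a proper arc crossing $\Gamma$ in $n\geqslant1$ points. Number the lines from left to right as seen when approaching $\alpha$, and label their top and bottom points on the disc $\alpha\times[0,1]$ by
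\[
t_i=i,\qquad b_i=1-i\qquad\text{in }\Z/2n.
\]
To \emph{twist along $\alpha$} is to cut along this disc and reglue by a rotation, matching $p$ on the far side with $p+2$ on the near side. Given disjoint twisting arcs, the components into which they cut $\Gamma$ are called \emph{segments}. The components into which they and $\Gamma$ cut $\Sigma$ are called \emph{regions}.

\begin{lemma}\label{lem:normal}
Every sutured handlebody is obtained by twisting along disjoint arcs, in such a way that all segments are arcs and all regions are discs.
\end{lemma}

\begin{proof}
Write the handlebody as $\Sigma\times[0,1]$, with $\Sigma$ a disc with bands. Isotope $\gamma$ so that it crosses $\partial\Sigma\times[0,1]$ in vertical arcs, every component does so, and half of the strands over each band are on top. The top and bottom sutures then agree outside a disc. Extend this to a half-disc $\Sigma_0$ meeting $\partial\Sigma$ in a short arc. By letting the short arc contain a suture or not, we make the number $n$ of lines entering $\Sigma_0$ odd. The sutures over $\Sigma_0$ form a crossingless matching of $\Z/2n$.

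Call a matching realizable if it arises from lines and twisting arcs in $\Sigma_0$. The matching $\{i,1-i\}$ is realized by lines ending on $\partial\Sigma$. A further twisting arc rotates a realizable matching by two steps. Cutting the leftmost or rightmost line, and running both ends to $\partial\Sigma$, applies the Temperley--Lieb generator at $\{0,1\}$ or $\{n,n+1\}$. As $n$ is odd, even rotations conjugate these two to all the generators. The generators take any matching to any other, and steps that would create a closed loop can be omitted. So every matching is realizable.

Finally, twisting along $n$ parallel copies of an arc with $n$ crossings does not change the sutured manifold. Add such families until $\Sigma$ is cut into discs and each closed curve of $\Gamma$ is crossed.
\end{proof}

\subsection{The states}

Fix such a form for $M$, with segments numbered $1,\dots,k$. Place a row of three tubes on each segment, and let $J$ be the set of all the tubes. Call $v\subset J$ \emph{full} if it meets every segment. For full $v$, we cut $M_v$ as follows. Going around each region, join consecutive tubes by a square close to the boundary of the region. If $\partial\Sigma$ intervenes, join each of the two tubes to it by a product disc instead. The pieces are:
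\begin{itemize}
\item a prism for each region, and a lens between consecutive tubes of a segment;
\item a ball at each end of $\Gamma$, with two product faces, which has one suture by (\ref{eq:arcs});
\item a \emph{slab} around each twisting arc.
\end{itemize}

Each end of a slab consists of halves of $n$ tubes, squares $Q_1,\dots,Q_{n-1}$ between them, and two outer product discs. Decompose along the product discs and draw each square as a crossing. Let $G_c$ be the diagram in a disc formed by a chord from $c$ to $c+n$, crossed by the chords from $c-i$ to $c+i$ for $1\leqslant i<n$. By (\ref{eq:arcs}) the near end is $G_1$. The far end is $G_0$ without the twist, and $G_2$ with it. The reflection $p\mapsto2-p$ fixes $G_1$ and exchanges $G_0$ with $G_2$. Therefore:
\begin{equation}\label{eq:mirror}
\text{a slab is the mirror image of the untwisted slab.}
\end{equation}
The reflection preserves each square at either end, and exchanges its two decompositions.

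The untwisted slab is a union of prisms and lenses. So a slab is cut into mirror images of these. In particular it contains, for each $i$, a square $E_i$ separating the faces to the left of the $i$th tubes from those to the right. After triangulating the prisms, we see that $M_v$ is cut by product discs and squares into balls \emph{with at most three square faces each}. By (\ref{eq:balance}), (T2) and (T4), an element of $\cS(M_v)$ is a state if and only if it is in range on all these discs.

Fix $s\in\cS(M)$. Each tube is joined to $\partial\Sigma$ by a vertical disc, so the meridians are independent and the lifts of $s$ to $\cS(M_v)$ form a torsor over $\Z^v$. We write them as \emph{height functions} $h:v\to\Z$, so that filling is restriction. Orient $\Gamma$ as the boundary of the positive part of $\Sigma$. We choose the origin, and one orientation of the plane for all the meridians, so that the jump between tubes $z<z'$ on a segment is $h_{z'}-h_z$. Let $\min_i$ and $\max_i$ be the extreme heights on segment $i$.

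\begin{lemma}\label{lem:states}
The states over $s$ are the height functions satisfying the following conditions. Each condition has its own integer $c$, which is independent of the full set $v$.
\begin{itemize}
\item[(i)] Heights are non-decreasing along each segment, and $\max_i-\min_i\leqslant1$.
\item[(ii)] If two segments border a common region, then $h_z-h_{z'}\in\{c,c+1\}$ for all $z$ on the first and $z'$ on the second.
\item[(iii)] For each arc of $\partial\Sigma$ and each segment bordering a common region, $h_z=c$ on that segment.
\item[(iv)] If segment $i$ ends and segment $j$ begins at one point of a twisting arc, then $\max_i-\min_j\in\{c,c+1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Conditions (i)--(iii) say that all the discs (T1) within regions are in range. Their constants do not depend on the choice of a tube in a segment, by (T4) and (\ref{eq:balance}) for a triangle with two corners on that segment. Apply (\ref{eq:balance}) to the part of a slab on the left of one of its squares $E_l$. The sum over the faces at each end telescopes. So $d_{E_l}$ is, up to sign and a constant, the difference of the heights of the $l$th tubes at the two ends. One of these tubes is last on its segment, and the other is first. Thus (iv) says that the $E_l$ are in range. The remaining discs in a slab are diagonals of prisms, and are in range once the faces are.
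\end{proof}

The \emph{cell} of $h$ is the open cell of $\R^k$ on which $\lfloor p_i\rfloor=\min_i$ and $\lceil p_i\rceil=\max_i$. Given (i), the other conditions depend only on the cell, and have the forms in Theorem \ref{thm:model}. We define $P_s$ to be the union of the cells satisfying them. There are finitely many, since each is the cell of a state of $M_J$.

Two properties of $P_s$ matter. First, $\lceil p_i\rceil-\lfloor p_j\rfloor$ can only decrease on passing to a face. So $P_s$ is \emph{order convex}: a cell lying between two of its cells in the face order belongs to it. Second, floor and ceiling commute with maxima, so $P_s$ is closed under coordinatewise maximum.

As an example, let $\Gamma$ be three parallel essential circles in an annulus, with $q$ radial twisting arcs. For the middle $s$, the set $P_s$ is $[0,1]^q$ with the faces $\{p_i=0,\,p_{i+1}=1\}$ removed, $i\in\Z/q$. For $q=1,2,3$ its Borel--Moore homology has dimension $1,1,2$. These are the known values for the corresponding solid tori, which have two, two and six sutures.

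\subsection{Pairs of states}

Consider the height functions on one row of three tubes. Over a point of $\R$ there are seven, one for each non-empty subset of the tubes. Over the open interval $(0,1)$ there are five. Writing $*$ for a filled tube, filling joins these five in a path:
\begin{equation}\label{eq:path}
01*\;\longleftarrow\;011\;\longrightarrow\;0{*}1\;\longleftarrow\;001\;\longrightarrow\;{*}01.
\end{equation}
Suppose the edge maps within each family are isomorphisms. By removing acyclic quotient complexes with two terms, we can reduce the seven to any chosen singleton, and the five to any chosen pair. We call this \emph{collapsing}.

\begin{lemma}\label{lem:half}
Let $N=3$, and let $M$ be cut into balls by product discs and squares disjoint from a front $a$. Let $z$ be a standard tube in front of $a$, and write $x^j\in\cS(M_z)$ for the lift of $x$ with jump $j$. Suppose $x_1$, $x_2$ and $x_1^1$ are states, and $x_2^1$ is not. Then filling is an isomorphism
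\[
\I(M_z;x_1^1,x_2^0)\longrightarrow\I(M;x_1,x_2).
\]
The same holds with the two slots exchanged.
\end{lemma}

\begin{proof}
In front of $a$ drill a tube $y$ of twisting $-1$, and place a row of three tubes in front of $y$. All the resulting manifolds are cut into balls by product discs and squares. By (T3), the front $a$, the tube $y$ and the first tube present in the row merge into a copy of $a$. So the vertices of the cube with one or two tubes have the groups of $M$ or $M_z$. Let $y_j\in\cS(M_y)$ be the image of $x_j$ under filling. Over $y_j$, the product disc pins the height of the first tube present. By Lemma \ref{lem:unit} the pinned value is the same for all three tubes, and we call it $0$.

In rank two, by Lemma \ref{lem:unit}, the non-empty vertices have $7+5$ generators over $y_1$ and $7$ over $y_2$. By Theorem \ref{thm:cube}, $\dim V(M_y;y_1)$ is even. By (\ref{eq:states}) it is therefore zero, and so $\I(M_y;y_1,y_2)=0$ in rank three.

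By Theorem \ref{thm:cube} again, the non-empty vertices over $(y_1,y_2)$ form an acyclic complex in rank three. By (\ref{eq:states}) and Lemma \ref{lem:unit}, it consists of seven copies of the target of our map and five copies of the source. It collapses to the map itself.
\end{proof}

\begin{prop}\label{prop:lines}
For full $v$, the group $\I(M_v;\x)$ is one-dimensional if every $x_j$ is a state, and zero otherwise.
\end{prop}

\begin{proof}
By (\ref{eq:states}) we may assume that $N=3$ and that $x_1,x_2$ are states. Decompose along the product discs and the squares that are not split. Each ball has at most three square faces, so by (\ref{eq:balance}) it has zero or two split faces.

A ball with two split faces has one suture in each of two complementary decompositions. No arc can join two corners of the same face, since one of the two decompositions would close it into a loop. So the ball is a square times an interval. What remains of $M_v$ is thus a union of balls with one suture and of mapping tori of squares, with split gradings. The monodromy is a half turn or the identity. In the first case the mapping torus is $L_2$, and contributes one dimension by Lemma \ref{lem:torus}. It remains to prove the same for the identity.

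Take a slab with three lines. Glue its two near squares to each other, and likewise its two far squares. Each gluing can be done in two ways, differing by a half turn. The states are given by the heights $h',h''\in\{0,1\}$ of the near and far middle tubes. Without the twist the condition would be $h'\leqslant h''$, so by (\ref{eq:mirror}) it is $h'\geqslant h''$. Drill $z$ in front of the near middle tube. Its height $h\in\{0,1\}$ is subject to $h'\leqslant h\geqslant h''$. So Lemma \ref{lem:half} applies with $x_1=(0,0)$ and $x_2=(1,1)$.

In the source of that map both states have $h=1$. The two squares joining $z$ to the outer tubes are not split, and decomposing along them leaves two mapping tori, one through each gluing. In the target $E_2$ is not split, and decomposing along it leaves one mapping torus through both gluings. Choose the gluings so that both monodromies in the source are half turns. Then the target is one-dimensional. Now change both gluings. The target is unchanged, and both monodromies in the source become the identity. So each contributes one dimension. Exchanging $x_1$ and $x_2$ gives the other split grading.
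\end{proof}

\begin{prop}\label{prop:edges}
Let $v$ and $v\setminus z$ be full. Filling $z$ is non-zero on each line of Proposition \ref{prop:lines} whose grading restricts to an $r$-tuple of states.
\end{prop}

\begin{proof}
If all jumps between $z$ and one of its neighbors on the segment vanish, use Lemma \ref{lem:unit}. Assume that this is not so.

Suppose $z$ has two neighbors. By (i), $N=3$ and the jumps on its two sides are $(1,0)$ and $(0,1)$. The two squares joining the neighbors are then not split, and $z$ is unknotted in the lens between them. Lemma \ref{lem:ball} applies, its hypothesis being supplied by Lemma \ref{lem:unit}.

Otherwise $z$ is at an end of its row, with one neighbor $z'$. Since some jump is non-zero, (iii) shows that the segment ends there on a twisting arc, as its $i$th line with $1<i<n$. Let $\x$ be the restricted grading, and $x_j^1$ the lifts with jump $1$ from $z'$. If some $x_j^1$ is not a state, use Lemma \ref{lem:half}.

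So suppose every $x_j^1$ is a state. For each of $Q_{i-1}$, $Q_i$ and $E_i$, moving the end of the square from $z'$ to $z$ changes $d$ by a fixed sign and keeps it in range. This determines $d(x_j)$ independently of $j$, so none of these squares is split. In the untwisted slab, join the far $i$th tube to the near $(i-1)$th and $(i+1)$th tubes by squares. With $Q_{i-1}$ and $Q_i$, these cut out a ball. Transport it by (\ref{eq:mirror}). By (\ref{eq:balance}), none of its four faces is split. Its boundary contains a neighborhood of $Q_{i-1}$, $Q_i$ and the piece of the long chord between them, and the front of $z'$ can be isotoped into this neighborhood. So $z$ is unknotted in the ball, and Lemmas \ref{lem:ball} and \ref{lem:unit} apply again.
\end{proof}

\subsection{The differential}

We now know which edge maps are non-zero. We do not know their values, or the higher terms of the differential. The next lemma shows that neither matters.

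\begin{lemma}\label{lem:rigid}
Let $P$ be a finite, order convex union of open cubical cells that is closed under coordinatewise maximum. Let $C$ be a $\Z/2$-graded complex with one line $C_c$ for each cell $c$ of $P$. Suppose that its differential maps $C_c$ into the lines of proper faces of $c$, with a non-zero component for each codimension one face in $P$. Then $H(C)\cong H_*^{BM}(P)$.
\end{lemma}

\begin{proof}
The components of $P$ are weakly contractible, by a classical argument on spaces with a mean; compare \cite{eckmann}. Indeed, on any homotopy group the maximum induces a homomorphism $(a,b)\mapsto\phi(a)\phi(b)$. Associativity gives $\phi\circ\phi=\phi$, and idempotence gives $\phi(a)^2=a$. Applying $\phi$ to the latter gives $\phi(a)=1$, and so $a=1$.

By order convexity, each interval $[c',c]$ in the poset of cells of $P$ is Boolean. These intervals are the cells of a cubical complex $\widehat P$, which is subdivided by the order complex of the poset. The order complex is a deformation retract of $P$. So $\widehat P$ has contractible components.

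Write the differential as $D_1+D_2+\cdots$, according to codimension. The ratios of the entries of $D_1$ to the cubical incidence numbers form a 1-cocycle on $\widehat P$ with values in $\C^*$. After rescaling the lines, $D_1$ is therefore the cubical boundary map, whose homology is $H^{BM}_*(P)$. The complex $\bigoplus_{c'\leqslant c}\mathrm{Hom}(C_c,C_{c'})$, with the graded commutator $[D_1,\cdot\,]$, is the cochain complex of $\widehat P$. If $D_l$ is the first non-zero term with $l\geqslant2$, it is an $l$-cocycle, and hence equals $[D_1,g]$ for an $(l-1)$-cochain $g$. Conjugating by $1+g$ removes it and changes only later terms. Repeat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Fix $s_1,\dots,s_r$ and put $P=P_{s_1}\times\dots\times P_{s_r}$. The cube on a row of three tubes is acyclic in either rank, by Theorem \ref{thm:cube}. Apply this to one segment at a time, and use Proposition \ref{prop:cube}(a). It follows that $\I(M;s_1,\dots,s_r)$ is the homology of the part of $\cC(M,J)$ over $(s_1,\dots,s_r)$ with $v$ full.

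By Proposition \ref{prop:lines}, this complex has one generator for each full $v$ and each $r$-tuple of height functions satisfying (i) whose cell lies in $P$. The differential restricts height functions, so it is filtered by the poset of cells. All edge maps between generators are non-zero, by Proposition \ref{prop:edges}. We claim that the generators over one cell have one-dimensional homology. We also claim that those over a cell and one of its codimension one faces in $P$ form an acyclic subquotient.

These sets of generators are products over the segments, so it suffices to cancel pairs on one segment. There the cell is a point, an interval or a unit square in $\R^r$. Points and intervals collapse to a single generator. For an interval with one endpoint, collapse to $0{*}1$ and to its face over that endpoint, and cancel the two.

Over a square there are three pairs of tubes, $12$, $13$ and $23$. There are also four triples $(i,j)\in\{2,3\}^2$, where $i$ and $j$ are the tubes at which the two heights rise. Cancel $(2,2)$ with $12$, and $(3,3)$ with $23$. Either remaining triple spans an acyclic subcomplex with $13$, and the other survives. Given a side of the square, exactly one of these two triples has a face over that side. Let that triple survive, collapse the side to this face, and cancel. This proves both claims.

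By homological perturbation we can now replace the generators over each cell by their homology. The result satisfies the hypotheses of Lemma \ref{lem:rigid}.
\end{proof}

\section{The general case}\label{sec:general}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The manifold $M$ is obtained from a handlebody by attaching 2-handles. We use induction on their number, for all sutures at once. If there are none, apply Theorem \ref{thm:model} and the K\"unneth formula.

Otherwise let $T$ be the cocore of a 2-handle, with its ends moved to $\gamma$, and give its tube a large twisting $n$. Since $H_2(M)=0$, its meridian $m$ has infinite order in $H_1(M_T)$. On the same line place three standard tubes on each side of $T$. Let $A$ be a set of these six tubes that meets both sides. The manifolds $M_T$, $M_A$ and $M_{A\cup T}$ have $H_2=0$ and need one 2-handle fewer, so the theorem holds for them.

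For $z\in A$, let $\delta_z$ be the function $d$ of the disc joining $T$ to $z$ on the left of the line, cooriented by $m$. Its range is $[0,n]$. The lifts to $M_{A\cup T}$ of an element of $\cS(M_A)$ are parametrized by $\delta_z\in\Z$.

\medskip
\emph{Claim.} Let $\widetilde\x$ lift $\x$. Filling $T$ is an isomorphism $\I(M_{A\cup T};\widetilde\x)\to\I(M_A;\x)$ if the target is zero, or if for some $z\in A$ we have $2\leqslant\delta_z(\widetilde x_j)\leqslant n-2$ for all $j$.

\medskip
We first prove surjectivity. Drill an extra standard tube $y$ in the place of $T$, and let $T$ run alongside one of the sutures of $y$, with twisting $n-1$ relative to it. Filling $y$ recovers $M_{A\cup T}$. On the other hand, $T$ can be shrunk along this suture, so the group with both tubes drilled is $\I(M_{A\cup y})\otimes\I(L_{n-1})$. Fill $T$ first and then $y$. By Lemmas \ref{lem:torus} and \ref{lem:unit}, this surjects onto $\I(M_A;\x)$ from each of a box of $(n-1)^r$ gradings. Filling in the other order shows that filling $T$ is surjective from each of a box of $(n-1)^r$ lifts of $\x$. If the target is non-zero, this box lies in $[0,n]^r$, and so contains $[2,n-2]^r$.

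In rank two, $T$ is unknotted in the lens between its two neighbors, and this lens has one suture in either decomposition. As in Lemma \ref{lem:ball}, the source vanishes if the target does, and otherwise the surjection is an isomorphism. In rank three the dimensions then agree, by the inductive hypothesis. This proves the claim.

\medskip
Choose a homomorphism $H_1(M_T)\to\Q$ taking the value $1$ on $m$. It gives affine functions $\lambda_T$ on $\cS(M_T)$ and $\lambda_z$ on each $\cS(M_z)$, the latter chosen independently of $n$. With $m$ suitably oriented, $\delta_z=\lambda_T-\lambda_z+c_z$ for constants $c_z$. The differences $c_z-c_{z'}$ are independent of $n$. This follows from (\ref{eq:balance}) for the triangle with corners $T,z,z'$, because extra twisting adds equally many rectangles to $R_+$ and $R_-$. Normalize $\lambda_T$ so that one $c_z$ is zero.

The finitely many gradings in which the groups $\I(M_A)$ are non-zero do not depend on $n$. Over these gradings $|\delta_z-\lambda_T|$ is therefore bounded independently of $n$. Put
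\[
W=\{\,y\in\cS(M_T):\; n/2\leqslant\lambda_T(y)<n/2+1\,\}.
\]
Each element of $\cS(M_A)$ has exactly one lift whose image in $\cS(M_T)$ lies in $W$. For large $n$ the claim applies to all $r$-tuples of such lifts, in both ranks.

In the cube on all seven tubes, take the subcomplex lying over $(s_1,\dots,s_r)$ in which, when $T$ is drilled, the gradings map into $W^r$. It exists by Proposition \ref{prop:cube}(a). By the claim, its part where $A$ meets both sides is acyclic. By Theorem \ref{thm:cube}, applied to the two rows, so is its part where $A$ is empty. This says that
\[
\I(M;s_1,\dots,s_r)\;\cong\bigoplus_{y_j\in W,\;\; y_j\mapsto s_j}\I(M_T;y_1,\dots,y_r).
\]
The set $W$ is the same in both ranks, and the theorem holds for $M_T$. So it holds for $M$.
\end{proof}

\appendix
\section{Appendix: closures and cubes}

\begin{proof}[Proof of Proposition \ref{prop:sutured}]
A closure is formed from $\widehat M=M\cup(F\times[0,1])$, with $F$ connected, by identifying its two boundary components with a diffeomorphism $h$. We take $h$ to be the identity on a genus one subsurface $F_0\subset F$. The bundle is dual to $(\mathrm{pt}\times S^1)+\eta$, where the point and the non-separating curve $\eta$ lie in $F_0$.

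Restriction $H_2(\widehat M,\partial\widehat M)\to H_2(M,\partial M)$ is onto, and its kernel consists of the classes $f\times[0,1]$ with $f\in H_1(F)$. A class $u$ extends over $Y$ when $h_*\partial_+u=\partial_-u$, and we then call it \emph{closed}.

As in the proofs of invariance in \cite{km-sutures,dis}, we can change $h$ by excision with a mapping torus, and add a handle to $F$ by torus excision with a genus two surface times a circle. On the top eigenspace of a fibered manifold, each $K_j$ is minus the Euler class of the fibration. This follows by applying (G1) to all nearby fibered classes. Both $K_j$ and Euler classes add under cutting and pasting. So these moves preserve $K_j-e_x$ on all classes that remain closed.

Any $u$ can be made closed at the cost of a handle. The class $\delta=h_*\partial_+u-\partial_-u$ is orthogonal to $\partial_-u'$ for every closed $u'$, since boundaries of surfaces in $\widehat M$ have zero intersection number. Add a handle with symplectic basis $c,c^*$, and compose $h$ with a map acting by
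\[
y\longmapsto y-\langle y,c^*\rangle\delta-\langle y,\delta\rangle c^*+\langle h_*\partial_+u,\delta\rangle\langle y,c^*\rangle c^*.
\]
This map is symplectic. The classes that were closed remain so, and $u+c\times[0,1]$ becomes closed. Hence every closure can be improved to one for which $H_2(Y)\to H_2(M,\partial M)$ is onto.

Next, $K_j-e_x$ vanishes on $R$, and on any closed class $f\times[0,1]$. For the latter, the classes from $F_0$ and from a new handle are vertical tori, on which both terms vanish. Modulo these, $f$ is a non-separating simple closed curve in $F\setminus F_0$. After changing $h$ by an element of the Torelli group, it too gives a vertical torus.

In an improved closure the even class $K_j$ therefore equals $e_{x_j}$ for a unique $x_j\in\cS(M)$. This defines the grading. To compare two improved closures, give them the same $F$, and take closed classes of the second that restrict to a basis. Make these closed in the first as above. The resulting closure shares with each of the two, after adding handles, a set of closed classes generating $H_2(M,\partial M)$. So the gradings agree. Part (a) follows from (G2) and torus excision.

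For the rest we use the construction in the surface decomposition theorem of \cite[\S\S6--7]{km-sutures}; see also \cite{li} and \cite[\S5]{dis}. If a disc has $n$ even, make the finger move that leaves $d_D$ and the decomposed manifold unchanged. Join opposite suture points of each disc by arcs running over separate handles of $F$. Each disc then extends to a surface with one boundary curve on each side. Choose $h$ to match these curves. This is compatible with improving the closure, after a correction by the Torelli group.

By that construction, the double curve sum $R'$ of $R$ and the resulting closed surfaces exhibits $Y$ as a closure of $M'$. The vertical fields of the two closures agree up to homotopy. The field $\xi$ is negatively normal to $R'$ only at points of the discs, so
\[
-\chi(R')-e_x(R')=2\sum_i d_{D_i}(x).
\]
Now (G1), applied with a single disc in each coorientation, gives (b). The class of $R'$ is the sum of the classes of its constituents, and the same is true of its Euler characteristic. So $K_j$ is maximal on $R'$ exactly when it is maximal on each constituent, which gives (c). In case (d), some suture of $M'$ bounds a disc and is non-separating in $R'$. Compressing lowers the genus of $R'$, so by (G1) no $K_j$ is maximal on it. All the excision cobordisms used are products over the interior of $M$ away from the discs, which gives the last assertion.
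\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cube}]
We use the standard maps for families of broken metrics \cite{km-unknot,scaduto}. The moduli spaces, orientations and representatives of the $\mu$-classes are those of \cite{km-knot,culler,dx}. All bundles are admissible, so there are no reducibles.

Choose a point and closed surfaces $S_i\subset Y_J$ in general position, among them $R$. Let $O(v)$ index the point and those surfaces that miss the meridians of all tubes outside $v$. Let $\mu_i$ be a generic linear combination of the classes $\mu_k$ of the $i$th of these, so that it separates their joint eigenvalues.

For $v\supset v'$ and $O\subset O(v')$, attach the handles of $v\setminus v'$ to the cylinder at independently varying times. Also cut down by each $\mu_i$ with $i\in O$, at its own varying time. Counting solutions that are isolated modulo translation defines a map $D^O_{vv'}$. Bubbling does not affect the moduli spaces of dimension at most one. A bubble on $l\leqslant3$ of the surfaces has codimension at least $4N-4-l(2N-4)\geqslant2$, and a bubble at the point has codimension at least $2N$. So the ends of the one-dimensional spaces are the breakings along the $Y_u$.

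Let $C_v$ be the Floer complex of $Y_v$, and let $\Lambda_v$ be the exterior algebra on variables $\epsilon_i$, $i\in O(v)$. Regard $\Lambda_v$ as a quotient of $\Lambda_J$. The relations given by these ends say that
\[
\mathbb D=\sum D^O_{vv'}\,\epsilon_O\qquad\text{on}\qquad\bigoplus_vC_v\otimes\Lambda_v
\]
is an odd $\Lambda_J$-linear map of square zero. Setting $\epsilon=0$ gives the cube. By homological perturbation we replace each $C_v$ by its homology. The leading part of $\mathbb D$ at a vertex is then $\sum\mu_i\epsilon_i$.

Call a map from $v$ to $v'$ \emph{homogeneous} if it preserves the generalized eigenvalues of all $\mu_i$ with $i\in O(v')$. Composites of homogeneous maps are homogeneous. We make $\mathbb D$ homogeneous by induction, first on $|v\setminus v'|$ and then on the degree in $\epsilon$. If all earlier terms are homogeneous, then $\mathbb D^2=0$ shows that the inhomogeneous part of the next term is a cocycle for $[\sum\mu_i\epsilon_i,\cdot\,]$. This is a Koszul complex, and on each inhomogeneous summand some $[\mu_i,\cdot\,]$ is invertible. So it is acyclic there. The cocycle is thus the coboundary of some $g$, and conjugating by $1+g$ removes it while changing only later terms.

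Now set $\epsilon=0$. The eigenvalues of the point and of $R$ split off $\cC(M,J)$. For (a), use an improved closure. Include surfaces extending a basis of $H_2(M,\partial M)$ and missing all the meridians. Include also, for each tube, a surface that has non-zero intersection number with its meridian and misses the others. At each vertex the available surfaces then detect the grading.

For (b), treat the cobordism as one more handle with its own time. For a disjoint union use product data, so that moduli spaces are products and a solution isolated modulo translation is constant on all but one component. For (c), define $\psi_k$ by cutting down once by $\mu_k(c)$ at a varying time. Cutting down by the same Chern class evaluated on the chain $S$ gives one more boundary term, which comes from $\partial S=c$ and is $\psi_k$. This is the first order part of the Fukaya--Floer construction in \cite[\S3]{dx}. It is additive in the chain, which gives the last statement.
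\end{proof}

\begin{thebibliography}{99}
\bibitem{bly} J. Baldwin, Z. Li, F. Ye, \emph{Sutured instanton homology and Heegaard diagrams}, Compos. Math. 159 (2023).
\bibitem{blsy} J. Baldwin, Z. Li, S. Sivek, F. Ye, \emph{A spectral sequence from knot Floer homology to instanton knot homology}, arXiv:2612.26867.
\bibitem{bs-contact} J. Baldwin, S. Sivek, \emph{Instanton Floer homology and contact structures}, Selecta Math. 22 (2016).
\bibitem{bs-trefoil} J. Baldwin, S. Sivek, \emph{Khovanov homology detects the trefoils}, Duke Math. J. 171 (2022).
\bibitem{cs} W. Chen, C. Scaduto, \emph{Nilpotency in instanton homology, and the framed instanton homology of a surface times a circle}, arXiv:1612.08690.
\bibitem{culler} L. Culler, \emph{The blowup formula for higher rank Donaldson invariants}, Ph.D. thesis, MIT, 2014.
\bibitem{cdx} L. Culler, A. Daemi, Y. Xie, \emph{Surgery, polygons and $SU(N)$-Floer homology}, J. Topol. 13 (2020).
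\bibitem{dis} A. Daemi, N. Iida, C. Scaduto, \emph{Rank three instantons, representations and sutures}, arXiv:2402.10448.
\bibitem{dx} A. Daemi, Y. Xie, \emph{Sutured manifolds and polynomial invariants from higher rank bundles}, Geom. Topol. 24 (2020).
\bibitem{eckmann} B. Eckmann, \emph{R\"aume mit Mittelbildungen}, Comment. Math. Helv. 28 (1954).
\bibitem{fs} R. Fintushel, R. Stern, \emph{The blowup formula for Donaldson invariants}, Ann. of Math. 143 (1996).
\bibitem{gl} S. Ghosh, Z. Li, \emph{Decomposing sutured monopole and instanton Floer homologies}, arXiv:1910.10842.
\bibitem{juhasz} A. Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. 12 (2008).
\bibitem{km-sutures} P. Kronheimer, T. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010).
\bibitem{km-knot} P. Kronheimer, T. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. 4 (2011).
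\bibitem{km-unknot} P. Kronheimer, T. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES 113 (2011).
\bibitem{li} Z. Li, \emph{Knot homologies in monopole and instanton theories via sutures}, J. Symplectic Geom. 19 (2021).
\bibitem{ly} Z. Li, F. Ye, \emph{Instanton Floer homology, sutures, and Heegaard diagrams}, J. Topol. 15 (2022).
\bibitem{mm} M. Mari\~no, G. Moore, \emph{The Donaldson--Witten function for gauge groups of rank larger than one}, Comm. Math. Phys. 199 (1998).
\bibitem{mathews} D. Mathews, \emph{Itsy bitsy topological field theory}, Ann. Henri Poincar\'e 15 (2014).
\bibitem{munoz} V. Mu\~noz, \emph{Ring structure of the Floer cohomology of $\Sigma\times S^1$}, Topology 38 (1999).
\bibitem{scaduto} C. Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. 8 (2015).
\bibitem{ty} L. Tang, F. Ye, \emph{Eigendecomposition for instantons via $\infty$-category}, arXiv:2611.30364.
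\bibitem{ye} F. Ye, \emph{An infinity-categorical TQFT from instantons}, arXiv:2606.29902.
\bibitem{zarev} R. Zarev, \emph{Bordered Floer homology for sutured manifolds}, arXiv:0908.1106.
\bibitem{iso} \emph{Sutured instanton homology is isomorphic to sutured Heegaard Floer homology}, preprint, arXiv:2612.38353.
\end{thebibliography}

\end{document}
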